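\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Match}{\mathrm{Match}}
\newcommand{\Clust}{\mathrm{Cluster}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\point}{\mathsf{point}}
\newcommand{\enda}{\mathsf{ends}}
\newcommand{\leaf}{\mathsf{leaf}}
\newcommand{\hash}{\mathrm{hash}}

\title{Online Clustering with Movement Cost\\ against Oblivious Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

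\begin{document}
\maketitle

\begin{abstract}
In online clustering with movement cost, an algorithm maintains $k$ centers. In each round it pays for moving them, and it pays a norm of the distances from that round's requests to the centers. Coester, Huang and Mitzenmacher reduced this problem to the $k$-server problem. Their reduction gives competitive ratio $O(k)$ for all monotone norms. Against oblivious adversaries it gives $O(\log^2 k)$ for the $\ell_1$-norm, that is, for the $k$-median objective.

We show that this exponential gain from randomization is impossible for every other $\ell_p$-norm. For each fixed $p\in(1,\infty]$, every randomized algorithm has competitive ratio $k^{\Omega(1/\log\log k)}$ against oblivious adversaries, even on the real line. This covers the $k$-center objective and the square root of the $k$-means objective, where the best previous lower bound was $\Omega(\log^2k)$. The bound is unconditional. Its proof embeds a recursively composed probabilistically checkable proof into the positions that the centers leave uncovered.

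For general monotone norms we prove a polynomial lower bound of $\Omega((k/\log k)^{1/3})$ on uniform metrics. In contrast, an algorithm with $O(k\log k)$ centers can be $O(\log^3k)$-competitive for all monotone norms on all metrics.
\end{abstract}

\section{Introduction}

A clustering that has to follow changing data faces two costs. Its centers should stay close to the current data points, and relocating them is expensive. When the data is a single point that must be covered exactly, this is the $k$-server problem~\cite{MMS88}. There, the power of randomization is now understood. The deterministic competitive ratio is $k$~\cite{MMS88,CKZ26}. Against oblivious adversaries, the lower bound of $\Omega(\log^2k)$~\cite{BCR23} is matched by a recently announced algorithm~\cite{OAI26}.

We ask how much randomization helps when each round brings a whole set of points. The model is due to Coester, Huang and Mitzenmacher~\cite{CHM26}.

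\begin{definition}[Online Clustering with Movement Cost (CMC)]
An algorithm controls $k$ centers in a metric space $(X,d)$, starting from a configuration $C_0$. In round $t$ it sees a finite request set $R_t\subseteq X$, selects a configuration $C_t$, and pays
\[
\Clust_t(R_t,C_t)+\Match(C_{t-1},C_t).
\]
The first term is the clustering cost. The second is the cost of a cheapest matching between the two configurations.
\end{definition}

\paragraph{Objectives.} In the \emph{norm-of-distances} model, which is our default, the clustering cost is $\|(d(r,C_t))_{r\in R_t}\|$ for a monotone norm that is revealed with $R_t$. The norms $\ell_1$, $\ell_2$ and $\ell_\infty$ give $k$-median, the square root of $k$-means, and $k$-center. In the \emph{norm-of-radii} model, requests are assigned to centers and the norm is applied to the $k$ cluster radii.

\paragraph{Adversary Models.} An oblivious adversary commits to the input in advance. An adaptive online adversary watches the algorithm, but must also serve the input online~\cite{BBKTW94}. Against the latter, the competitive ratio of CMC is $\Theta(k)$~\cite{CHM26}. The upper bound feeds randomly sampled requests to a $k$-server algorithm, at rates that depend on that algorithm's current configuration. For (weighted) $\ell_1$-norms the rates are constant, so the reduction works for oblivious adversaries and yields ratio $O(\log^2k)$. For objectives such as $k$-center, the ratio against oblivious adversaries was left between $\Omega(\log^2k)$ and $O(k)$. In particular, it was open whether they are any harder than the $k$-server problem.

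\subsection{Our Results and Techniques}

Our main result is that they are much harder.

\begin{theorem}[$\ell_p$-Norms, Line]\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $k$ and all $p\in(1,\infty]$. On the real line, every randomized algorithm for online CMC with the $\ell_p$-norm has competitive ratio at least
\[
\frac{c}{\log\log k}\cdot k^{\,c(1-1/p)/\log\log k}
\]
against oblivious adversaries. This holds in both the norm-of-distances and the norm-of-radii model, with request sets of at most $k$ points.
\end{theorem}

For fixed $p>1$ the bound is $k^{\Omega(1/\log\log k)}$, which eventually exceeds $2^{(\log k)^{1-\varepsilon}}$ for every $\varepsilon>0$. So $k$-median is the only $\ell_p$-norm of distances with a polylogarithmic competitive ratio. No black-box reduction to the $k$-server problem can preserve ratios against oblivious adversaries for the others.

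The dependence on $p$ has the right form. For request sets of at most $k$ points we have $\|v\|_p\le\|v\|_1\le k^{1-1/p}\|v\|_p$, so the $k$-median algorithm is $O(k^{1-1/p}\log^2k)$-competitive for the $\ell_p$-norm of distances. For such inputs the ratio is polylogarithmic if $1-1/p=O(\log\log k/\log k)$, and it is not if $1-1/p=\omega((\log\log k)^2/\log k)$.

When the adversary may choose the norms, the lower bound becomes polynomial.

\begin{theorem}[Monotone Norms, Uniform Metric]\label{thm:monotone}
On a uniform metric with at most $2k$ points, every randomized algorithm for online CMC with arbitrary monotone norms has competitive ratio $\Omega((k/\log k)^{1/3})$ against oblivious adversaries.
\end{theorem}

Neither lower bound uses a complexity assumption or the result of~\cite{OAI26}. Both rely on the limited number of centers, and this is unavoidable.

\begin{theorem}[Additional Centers, General Metrics]\label{thm:augment}
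Suppose the $k$-server problem on $(X,d)$ has an $\alpha$-competitive algorithm against oblivious adversaries, and let $N\ge2$ be an integer. Then online CMC with arbitrary monotone norms has an algorithm with $Nk$ centers that is $O((N+k^{1/N})\alpha)$-competitive against oblivious adversaries with $k$ centers.
\end{theorem}

With~\cite{OAI26} and $N=\lceil\log 2k\rceil$, this gives ratio $O(\log^3k)$ with $O(k\log k)$ centers.

\paragraph{Techniques.} On an instance with slightly more than $k$ relevant points, a configuration is described by its \emph{holes}, the points without a center. Our adversary hides a codeword in its holes and reveals random constraints on it, one at a time. A configuration chosen before a constraint is revealed will probably be far from satisfying it. The algorithm must then move a constant fraction of its holes or pay a large clustering cost. The adversary knows all the constraints in advance and moves once.

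The task is to make the clustering cost check the constraints. An arbitrary monotone norm can be tailored to do so. The $k$-center objective cannot: essentially, it only reports whether a request set contains a hole. We get around this by giving each hole two coordinates. The \emph{coarse} coordinate is expensive to change and stores a symbol of the codeword. The \emph{fine} coordinate is cheap to change and stores the answers to one test of a probabilistically checkable proof (PCP) for the current constraint. A request set consists of all positions that give a certain value to a certain proof variable. For $p>1$ the cost is strictly concave in the number of requested holes, so holes that agree on a value share the cost of one request. A cheap configuration therefore gives only a few popular values to each variable, and we construct a PCP that remains sound against such short lists of values.

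The number of centers is roughly the number of tests times the number of possible answers to a test. For lists of size $\ell$, our PCP composes a low-degree test with itself $O(\log\log\ell)$ times over a field of size $\ell^{O(1)}$. The analysis must keep the size of the decoded lists from growing with the depth. Checking two independent points at every level achieves this.

\paragraph{Outline.} Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:lower} proves Theorem~\ref{thm:monotone} as a warm-up and reduces Theorem~\ref{thm:main} to the existence of a combinatorial object, which Section~\ref{sec:pcp} constructs. Section~\ref{sec:augment} proves Theorem~\ref{thm:augment}, and Section~\ref{sec:conclusion} discusses the remaining gaps.

\subsection{Related Work}

\paragraph{Online Clustering.} Before~\cite{CHM26}, the $k$-median objective was studied on the line under the name facility reallocation~\cite{KW22,FKK21}. Bubeck, Rabani and Sellke~\cite{BRS21} handled singleton requests. They also showed that chasing arbitrary convex functions with several servers admits no competitive algorithm. CMC, in contrast, always admits ratio $O(k)$, so our lower bounds concern only what can be gained from an oblivious adversary. Additional centers have been used to obtain competitive algorithms for consistent clustering~\cite{BLY25}.

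\paragraph{Probabilistically Checkable Proofs.} Our verifier is built from known ideas: proof composition~\cite{AS98}, proofs of proximity~\cite{BGHSV06,DR06}, and the low-degree test of Raz and Safra~\cite{RS97}. Its recursion, which alternates a power substitution with a restriction to a low-dimensional manifold, follows Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS11}. Dinur, Harsha and Kindler~\cite{DHK15} first controlled the growth of lists over a non-constant number of compositions, by a different method. Charging for the number of values given to each variable comes from hardness proofs for minimization versions of label cover~\cite{DS04}. We need one encoding that serves many successive statements, together with soundness against lists, so we give a direct construction. Its only black box is the low-degree test.

\paragraph{Lower Bounds for Online Algorithms.} Hardness of approximation has been used to prove lower bounds for polynomial-time online algorithms, for example for set cover~\cite{Kor04}. Our bounds apply to algorithms with unlimited computational power. The warm-up plants an exponentially large family of cheap sets in a cost function, an idea that also appears in the learning lower bound of Balcan and Harvey~\cite{BH11}.

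\section{Preliminaries}\label{sec:prelim}

Let $[n]=\{1,\dots,n\}$, and let $\log$ denote the binary logarithm. A norm is \emph{monotone} if $0\le u\le v$ implies $\|u\|\le\|v\|$. We use the conventions $1/\infty=0$ and $0^{1/p}=0$ for all $p\le\infty$. We identify centers across rounds by following the cheapest matchings.

An algorithm is $\alpha$-competitive against oblivious adversaries if $\E[\cost]\le\alpha\cdot\cost^*+\beta$ on every fixed input. Here $\cost^*$ is the offline optimum and $\beta$ does not depend on the input. Our hard inputs consist of arbitrarily many independent random \emph{phases}. Suppose that every deterministic algorithm pays at least $a$ per phase in expectation, from any starting configuration, and that some offline solution pays at most $a'$ per phase in expectation. Then Yao's principle gives $\alpha\ge a/a'$.

We use the Johnson bound in the following form.

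\begin{lemma}\label{lem:johnson}
If $T$ events each have probability at least $\theta>0$, and the intersection of any two has probability at most $\theta^2/2$, then $T\le2/\theta$.
\end{lemma}
\begin{proof}
Let $Y$ count the events that occur, and let $\mu=\E[Y]\ge T\theta$. Then $\mu^2\le\E[Y^2]\le\mu+T^2\theta^2/2\le\mu+\mu^2/2$, so $\mu\le2$.
\end{proof}

The degree of a polynomial always means its total degree. By the Schwartz--Zippel lemma, distinct polynomials of degree at most $E$ over a finite field $\F$ agree on at most an $E/|\F|$ fraction of the points. A \emph{plane} is a two-dimensional affine subspace. We need the plane-versus-point test of Raz and Safra~\cite{RS97} in list-decoding form. The statement below is a special case, with weaker constants, of the list-decoding soundness theorem of Moshkovitz and Raz~\cite{MR08}: take dimension five, and let their subfield be the whole field.

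\begin{theorem}[Low-Degree Test~\cite{RS97,MR08}]\label{thm:ldt}
There is an integer $c_0\ge1$ with the following property. Let $E\ge1$ be an integer, let $0<\eta\le1/2$, and let $\F$ be a finite field with $|\F|\ge(E/\eta)^{c_0}$. Let $\varphi\colon\F^5\to\F$, and for each plane $\pi\subseteq\F^5$ let $P_\pi$ be a polynomial of degree at most $E$ on $\pi$. Then there is a set $\mc Q$ of at most $c_0/\eta$ polynomials of degree at most $E$ on $\F^5$ such that, for a uniformly random plane $\pi$ and a uniformly random point $\xi\in\pi$,
\[
\Pr\bigl[P_\pi(\xi)=\varphi(\xi)\text{ and }P_\pi\ne Q|_\pi\text{ for all }Q\in\mc Q\bigr]\le\eta .
\]
\end{theorem}

\section{The Lower Bounds}\label{sec:lower}

\subsection{Warm-Up: Arbitrary Monotone Norms}

We start with the case where a norm can be designed for each constraint. The codewords are random sets of holes, and each constraint reveals one letter of the name of the adversary's set.

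\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Let $k$ be large and set
\[
G=\bigl\lfloor\tfrac15(k/\ln k)^{1/3}\bigr\rfloor,\qquad J=\lceil2G\ln(2k)\rceil,\qquad \tau=\lceil G\ln(2J)\rceil,\qquad h=G\tau .
\]
Then $\tau\le2G\ln k$ and $h\le k$. Let $X$ be the uniform metric on $k+h$ points.

\begin{claim}\label{claim:sets}
There are $h$-element sets $F_b\subseteq X$, indexed by $b\in[2J]^G$, such that every $h$-element set $H\subseteq X$ has $|F_b\cap H|>\tau$ for fewer than $J$ indices $b$.
\end{claim}
\begin{proof}
Put each point into each $F_b$ independently with probability $2h/(k+h)$. There are at most $e^\tau$ indices. By a Chernoff bound, some $F_b$ has fewer than $h$ points with probability at most $e^{\tau-h/4}<1/2$.

For a fixed $H$, the mean of $|F_b\cap H|$ is $\mu\le2G^2\tau^2/k\le e^{-3}\tau$. Hence $\Pr[|F_b\cap H|\ge\tau]\le(e\mu/\tau)^\tau\le e^{-2\tau}$. The probability that this happens for some $H$ and some $J$ distinct indices is at most $(2k)^he^{-\tau J}<1/2$. Fix an outcome that avoids both failures, and shrink each set to size $h$.
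\end{proof}

A phase draws $b\in[2J]^G$ uniformly and has $G$ rounds, each requesting all of $X$. In round $i$, call $T\subseteq X$ \emph{admissible} if $|T\cap F_{b'}|\le\tau$ for every $b'$ that begins with $b_1,\dots,b_i$. The norm of round $i$ is
\[
\|v\|=\max_{T\text{ admissible}}\ \sum_{r\in T}|v_r|.
\]
Singletons are admissible, so this is a monotone norm. The offline solution occupies $X\setminus F_b$ throughout the phase. It pays at most $h$ to get there and at most $\tau$ per round, so at most $2h$ in total.

Let $H$ be a set of $h$ points without an online center just before round $i$. It is independent of $b_i$. With probability at least $1/2$, the letter $b_i$ differs from the $i$-th letter of every index $b'$ with $|F_{b'}\cap H|>\tau$, and then $H$ is admissible. In that case each point of $H$ costs the algorithm one unit in this round, either for movement or for clustering. The algorithm thus pays at least $Gh/2$ per phase in expectation, and its ratio is at least $G/4$.
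\end{proof}

\subsection{Challenge Systems}

For $\ell_p$-norms, the constraints have to be checked by local tests. The next definition isolates what we need from them.

\begin{definition}[Challenge System]\label{def:system}
A \emph{challenge system} has a set $\Omega$ of $n$ \emph{tests}, an alphabet $[A]$, a set $[s]$ of \emph{views} with $s\ge2$, a number $m$ of \emph{steps}, a \emph{width} $w$, and a finite set of \emph{challenges}. For each step $i\in[m]$ and each challenge $b$, it specifies the following for every test $\omega$:
\begin{itemize}[itemsep=0em,topsep=0.3em]
\item a nonempty set of at most $w$ variables that $\omega$ \emph{reads};
\item for each view, the value that this view gives to each of these variables;
\item for each symbol $a\in[A]$, a set of views that are \emph{valid} for $(\omega,a)$.
\end{itemize}
An \emph{$\ell$-list assignment} gives each variable a list of at most $\ell$ values. A view of a test is \emph{listed} if every value it gives lies in the list of its variable.

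A word $y\in[A]^\Omega$ \emph{passes} test $\omega$ under a list assignment if some listed view of $\omega$ is valid for $(\omega,y_\omega)$. We consider two properties.
\begin{description}[itemsep=0em,topsep=0.3em]
\item[Completeness.] For all challenges $b_1,\dots,b_m$ there is a single word $x$ such that, for each $i$, in the system for $(i,b_i)$ the word $x$ passes every test under some $1$-list assignment.
\item[$\ell$-Soundness.] For every word $y$ and every step $i$, at least half of the challenges $b$ \emph{refute} $y$. This means that, in the system for $(i,b)$, the word $y$ passes at most $n/2$ tests under every $\ell$-list assignment.
\end{description}
\end{definition}

\begin{theorem}\label{thm:system}
For every sufficiently large integer $L$ and $\ell=2^{2^{L-5}}$, there is a complete and $\ell$-sound challenge system with $m=A\ell$, $w=3L+1$ and $nAs\le\ell^{O(L)}$.
\end{theorem}

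\begin{theorem}\label{thm:reduction}
Suppose there is a complete and $\ell$-sound challenge system with $m=A\ell$. Then for all $k\ge nAs$ and $p\in(1,\infty]$, every randomized algorithm for online CMC on the line with the $\ell_p$-norm has competitive ratio $\Omega(\ell^{1-1/p}/w)$ against oblivious adversaries. The hidden constant is absolute. This holds in both models, with request sets of at most $k$ points.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:system} gives $\log(nAs)\le CL2^L$ for a constant $C\ge1$. Choose the largest $L$ with $CL2^L\le\log k$. Then $L\le\log\log k$ and $\log\ell=2^{L-5}=\Omega(\log k/\log\log k)$. Now apply Theorem~\ref{thm:reduction}.
\end{proof}

\subsection{The Reduction on the Line}

We now prove Theorem~\ref{thm:reduction}. Identify $\Omega$ with $[n]$, and set
\[
G=\ell^{1-1/p},\qquad B=12\ell s,\qquad K=mns\ell,\qquad\Gamma=K+2AB.
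\]

\paragraph{The Sites.} For $\omega\in[n]$, $a\in[A]$ and $v\in[s]$, place a \emph{site} $(\omega,a,v)$ at the point $\omega\Gamma+aB+v$. The $s$ sites with the same $(\omega,a)$ form a \emph{block}, and the $A$ blocks with the same $\omega$ form a \emph{row}. Each row has diameter less than $AB$. Place $k-n(As-1)$ spare sites at $-\Gamma,-2\Gamma,\dots$. The initial configuration $C_0$ consists of all sites except $(\omega,1,1)$ for $\omega\in[n]$, so it has exactly $k$ points.

\paragraph{The Requests.} A phase begins with $2K$ \emph{reset rounds}, each requesting the set $C_0$. Then come the steps $i=1,\dots,m$. Step $i$ draws a uniformly random challenge $b_i$ and uses the system for $(i,b_i)$. Let $\Delta_\nu$ be the number of tests that read the variable $\nu$. Define the following weighted sets, omitting empty ones.
\begin{itemize}[itemsep=0em,topsep=0.3em]
\item For a variable $\nu$ and a value $c$, the set $R_{\nu,c}$ contains the sites $(\omega,a,v)$ such that $\omega$ reads $\nu$ and its view $v$ gives $\nu$ the value $c$. It has weight $\Delta_\nu^{1-1/p}$.
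\item The set $R_\bot$ contains the sites $(\omega,a,v)$ such that $v$ is not valid for $(\omega,a)$. It has weight $n\ell$.
\end{itemize}
Let $W\ge1$ be the total weight. The step has $T=\lceil sW\rceil$ rounds, so $s\le T/W\le2s$. Each round independently requests one of these sets, with probability proportional to its weight. The input does not depend on the algorithm, and every request set has at most $k$ points.

\begin{claim}\label{claim:offline}
There is an offline solution with expected cost at most $27wmns$ per phase.
\end{claim}
\begin{proof}
The solution always occupies all sites but one hole in each row. Relocating a hole costs the distance between its old and new positions. The reset rounds are served in $C_0$ at no cost.

Let $x$ be the word that completeness provides for $b_1,\dots,b_m$. In step $i$, the hole of row $\omega$ is $(\omega,x_\omega,v)$, where $v$ is the valid view with which $x$ passes $\omega$. Entering these blocks and returning to $C_0$ after the last step costs at most $2nAB=24mns$. Moving the holes within their blocks costs at most $ns$ per step.

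Every hole is at distance $1$ from a center of its block. In both models, a request set containing $j$ holes therefore costs $j^{1/p}$. The set $R_\bot$ contains no hole. For each $\nu$, one set $R_{\nu,c}$ contains $\Delta_\nu$ holes and the others contain none. The expected clustering cost of a step is thus
\[
\frac TW\sum_\nu\Delta_\nu^{1-1/p}\Delta_\nu^{1/p}\le2s\cdot wn .
\]
The total is at most $(25+2w)mns$.
\end{proof}

Now fix a deterministic online algorithm, which may place its centers anywhere on the line. The \emph{territory} of a block is the set of points within distance $B/3$ of one of its sites. Territories are pairwise disjoint, since $s\le B/12$. A block is \emph{short} if its territory contains fewer than $s$ centers.

\begin{claim}\label{claim:short}
If the algorithm has paid less than $K$ in the current phase when a step begins, then every row has a short block at that time.
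\end{claim}
\begin{proof}
Some reset round had clustering cost less than $1/2$. In that round, each of the $k$ points of $C_0$ had its own center at distance less than $1/2$, and this accounts for all centers. No center has moved by $K$ or more since. Sites outside a row are at distance at least $\Gamma-AB>K+1/2+B/3$ from it. So the territories of a row contain only centers that were associated with that row, and there are $As-1$ of those.
\end{proof}

Call a site \emph{open} if every center is at distance at least $1/2$ from it.

\begin{claim}\label{claim:dodge}
If a request set contains $j$ sites from distinct rows that are open just before the round, then the algorithm pays at least $j^{1/p}/4$ in that round.
\end{claim}
\begin{proof}
Suppose $j'$ of these sites have a center at distance less than $1/4$ after the move. These centers are distinct, and each has moved at least $1/4$. The remaining sites force a clustering cost of at least $(j-j')^{1/p}/4$. For the norm of distances this is immediate. For the norm of radii, either they are assigned to distinct centers, each with radius at least $1/4$, or some radius is at least $(\Gamma-AB)/2\ge n/2$. Finally, $j'+(j-j')^{1/p}\ge j^{1/p}$.
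\end{proof}

\begin{claim}\label{claim:step}
Condition on any history after which a step begins and every row has a short block. Then the expected cost of the algorithm in this step is at least $nsG/64$.
\end{claim}
\begin{proof}
Let $(\omega,y_\omega)$ be the first short block of row $\omega$. The word $y$ is determined before the challenge is drawn, so the challenge refutes $y$ with probability at least $1/2$. Condition on such a challenge.

Call a round \emph{early} if the algorithm has moved a total distance less than $nB/16$ in the preceding rounds of this step. Consider its configuration just before an early round. If the block $(\omega,y_\omega)$ has no open site, then $s$ distinct centers are at distance less than $1/2$ from its sites. One of them began the step outside the territory, so it has moved at least $B/3-1/2\ge B/4$. Different rows use different centers, so this happens in at most $n/4$ rows. In each of the other rows, \emph{select} one open site $(\omega,y_\omega,v_\omega)$. The selection does not depend on the coming request.

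We show that the expected cost of the round is at least $nG/(16W)$. If a selected site lies in $R_\bot$, Claim~\ref{claim:dodge} gives at least $n\ell/(4W)$, which suffices. Otherwise all selected views are valid. Let $j_{\nu,c}$ be the number of selected sites in $R_{\nu,c}$, and put $c$ on the list of $\nu$ if $j_{\nu,c}\ge\Delta_\nu/\ell$. This is an $\ell$-list assignment, because $\sum_cj_{\nu,c}\le\Delta_\nu$.

Since $y$ is refuted, at most $n/2$ of the selected views are listed. So at least $n/4$ are not, and the sum of $j_{\nu,c}$ over the unlisted pairs $(\nu,c)$ is at least $n/4$. An unlisted pair with $j_{\nu,c}\ge1$ satisfies
\[
\Delta_\nu^{1-1/p}\,j_{\nu,c}^{1/p}=j_{\nu,c}\,(\Delta_\nu/j_{\nu,c})^{1-1/p}\ge G\,j_{\nu,c}.
\]
By Claim~\ref{claim:dodge}, the expected cost of the round is at least $\frac1{4W}\cdot G\cdot\frac n4$, as required.

Let $\lambda$ be the probability that all $T$ rounds are early. Summing over the rounds, the expected cost of the step is at least $\lambda TnG/(16W)\ge\lambda nsG/16$. It is also at least $(1-\lambda)nB/16\ge(1-\lambda)nsG/16$. Hence it is at least $nsG/32$. Removing the conditioning on the challenge loses a factor of two.
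\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
If the algorithm pays at least $K$ in a phase with probability at least $1/2$, its expected cost is at least $K/2\ge mnsG/2$. Otherwise, by Claim~\ref{claim:short}, each step satisfies the hypothesis of Claim~\ref{claim:step} with probability at least $1/2$. In both cases the expected cost of the phase is at least $mnsG/128$. By Claim~\ref{claim:offline}, the competitive ratio is at least $G/(3456w)$.
\end{proof}

\section{Constructing the Challenge System}\label{sec:pcp}

In this section we prove Theorem~\ref{thm:system}. The hidden word encodes a polynomial, and a challenge prescribes its value at a new point. The main component is a verifier that evaluates a committed polynomial at two given points while reading only $O(L)$ field elements.

Let $L$ be sufficiently large, let $c_0$ be as in Theorem~\ref{thm:ldt}, and set
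\[
\ell=2^{2^{L-5}},\qquad\Lambda=\ell^{11},\qquad A=\ell^{23},\qquad m=\ell^{24},\qquad E=\ell^{65},\qquad q=(\ell^{40}E)^{c_0}.
\]
All of these are powers of two. Let $\F$ be the field with $q$ elements. For $0\le h\le L$ let $D_h=144\cdot2^{2^h}$, and for $h\ge1$ let $\kappa_h=12\cdot2^{2^{h-1}}$. Thus
\[
\kappa_h^2=D_h,\qquad12\kappa_h=D_{h-1},\qquad D_L=144\ell^{32}\ge m .
\]
Honest polynomials at height $h$ of the recursion will have degree less than $D_h$. The soundness analysis allows the larger degrees $E_0=D_0$ and $E_h=\kappa_h(E_{h-1}+2)$. Since $E_h\le2\kappa_hE_{h-1}$, we have $E_h\le E_L\le24^LD_L\le D_L^2\le E$.

\subsection{The Verifier}

Write points of $\F^5$ as $(t,z)$ with $t\in\F$ and $z\in\F^4$. For each plane $\pi\subseteq\F^5$, fix an affine bijection $\psi_\pi\colon\F^2\to\pi$. At height $h\ge1$ and for $u_1,u_2\in\F^2$, define $\iota\colon\F^2\to\F^4$ and $\Phi\colon\F^5\to\F^4$ by
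\[
\iota(X_1,X_2)=(X_1,X_1^{\kappa_h},X_2,X_2^{\kappa_h}),\qquad
\Phi(t,z)=(1-t)\,\iota(u_1)+t\,\iota(u_2)+t(t-1)\,z .
\]
We suppress the dependence on $h,u_1,u_2$. The substitution $\iota$ trades degree for variables. The map $\Phi$ sends the slice $t=0$ to $\iota(u_1)$ and the slice $t=1$ to $\iota(u_2)$. On every other slice it is an affine bijection onto $\F^4$.

\paragraph{The Variables.} The variables are arranged in a tree whose root has height $L$. A node $N$ of height $h\ge1$ has a child $(N,u_1,u_2,\pi)$ of height $h-1$ for all $u_1,u_2\in\F^2$ and every plane $\pi\subseteq\F^5$.
\begin{itemize}[itemsep=0em,topsep=0.3em]
\item A node $N$ of height $0$ has a variable $\leaf[N]$, whose values are the bivariate polynomials of degree less than $D_0$.
\item A node $N$ of height $h\ge1$ has variables $\point_1[N,\rho]$ and $\point_2[N,\rho]$ for each $\rho\in\F^4$, with values in $\F$. For each of its children $N'$ it also has a variable $\enda[N']$, with values in $\F^2$.
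\end{itemize}

\begin{algorithm}[h]
\caption{$\Eval(N,u_1,u_2)$}\label{alg:eval}
\begin{algorithmic}[1]
\If{$N$ has height $0$}
  \State Read $f\gets\leaf[N]$ and \Return $(f(u_1),f(u_2))$
\EndIf
\State Choose a plane $\pi\subseteq\F^5$ and $\sigma_1,\sigma_2\in\F^2$ uniformly and independently
\State $N'\gets(N,u_1,u_2,\pi)$, and $\xi_j=(t_j,z_j)\gets\psi_\pi(\sigma_j)$ for $j=1,2$
\State Read $(e_1,e_2)\gets\enda[N']$
\State $(g_1,g_2)\gets\Eval(N',\sigma_1,\sigma_2)$
\For{$j=1,2$}
  \State Check that $\point_j[N,\Phi(\xi_j)]=(1-t_j)e_1+t_je_2+t_j(t_j-1)g_j$
\EndFor
\State \Return $(e_1,e_2)$
\end{algorithmic}
\end{algorithm}

The verifier is Algorithm~\ref{alg:eval}. A run from height $h$ reads $3h+1$ distinct variables, determined by its arguments and its random choices. A \emph{view} of the run consists of values for its $h$ variables $\enda$ and its one variable $\leaf$. The view gives each of the $2h$ variables $\point$ the unique value that satisfies the corresponding check. It also determines the output of the run.

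\begin{lemma}[Completeness]\label{lem:complete}
Let $N$ have height $h$, and let $f$ be a bivariate polynomial of degree less than $D_h$. There is an assignment to the variables of $N$ and its descendants under which, for all $u_1,u_2$, every run of $\Eval(N,u_1,u_2)$ passes all checks and returns $(f(u_1),f(u_2))$.
\end{lemma}
\begin{proof}
For $h=0$, set $\leaf[N]=f$. For $h\ge1$, every exponent in $f$ is less than $\kappa_h^2$. Writing the exponents in base $\kappa_h$ gives $f=F\circ\iota$ for a polynomial $F$ of degree at most $4(\kappa_h-1)$. Set $\point_j[N,\rho]=F(\rho)$ for $j=1,2$.

For a child $N'=(N,u_1,u_2,\pi)$, set $\enda[N']=(f(u_1),f(u_2))$. The polynomial
\[
F(\Phi(t,z))-(1-t)f(u_1)-tf(u_2)
\]
becomes zero when we substitute $t=0$ or $t=1$. So it equals $t(t-1)g(t,z)$ for a polynomial $g$. Since $\Phi$ has degree three, $g$ has degree less than $12\kappa_h=D_{h-1}$. Apply the induction hypothesis to $N'$ and $g\circ\psi_\pi$. The recursive call then returns $g_j=g(\xi_j)$, and both checks pass.
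\end{proof}

\subsection{Soundness against Lists}

The next lemma says that listed views can only report values of a few polynomials. The bound $\Lambda$ on their number is the same at all heights, and the error grows only additively.

\begin{lemma}[Soundness]\label{lem:sound}
Fix an $\ell$-list assignment. For every node $N$ of height $h$ there is a set $\mc F_N$ of at most $\Lambda$ bivariate polynomials of degree at most $E_h$ with the following property. For all $u_1,u_2\in\F^2$, with probability at least $1-5h/\ell$ over the random choices of $\Eval(N,u_1,u_2)$, every listed view outputs $(f(u_1),f(u_2))$ for some $f\in\mc F_N$.
\end{lemma}
\begin{proof}
We may assume that all lists are nonempty, since enlarging a list only adds listed views. For $h=0$, let $\mc F_N$ be the list of $\leaf[N]$.

Let $h\ge1$, and put $E'=E_{h-1}+2\le E$ and $\delta=\ell^{-9}$. For $\rho\in\F^4$, let $M(\rho)$ be the union of the lists of $\point_1[N,\rho]$ and $\point_2[N,\rho]$. It has at most $2\ell$ elements. Let $\mc H$ be the set of polynomials $F$ on $\F^4$ of degree at most $E'$ with
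\[
\Pr_{\rho\in\F^4}[F(\rho)\in M(\rho)]\ge\delta .
\]
To bound $|\mc H|$, order each $M(\rho)$ and choose $(\rho,i)\in\F^4\times[2\ell]$ uniformly. For $F\in\mc H$, the event that $F(\rho)$ is the $i$-th element of $M(\rho)$ has probability at least $\delta/(2\ell)$. Two such events hold together with probability at most $E/q\le\ell^{-40}$. Lemma~\ref{lem:johnson} gives $|\mc H|\le4\ell^{10}\le\Lambda$. Define
\[
\mc F_N=\{F\circ\iota:F\in\mc H\}.
\]
These polynomials have degree at most $\kappa_hE'=E_h$, and they do not depend on $u_1,u_2$.

Now fix $u_1,u_2$, and hence $\Phi$. For a plane $\pi$ with corresponding child $N'$, a \emph{candidate on $\pi$} is a polynomial on $\pi$ of the form
\begin{equation}\label{eq:candidate}
P(t,z)=(1-t)e_1+te_2+t(t-1)\,g\bigl(\psi_\pi^{-1}(t,z)\bigr),
\end{equation}
where $(e_1,e_2)$ is on the list of $\enda[N']$ and $g\in\mc F_{N'}$. There are at most $\ell\Lambda=\ell^{12}$ candidates on $\pi$, each of degree at most $E'$.

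Say that $P$ \emph{fits} at $\xi\in\pi$ if $P(\xi)\in M(\Phi(\xi))$. Let $\mathrm{agr}(P)$ be the fraction of points of $\pi$ at which $P$ fits. Call $P$ \emph{heavy} if $\mathrm{agr}(P)\ge\ell^{-2}$, and \emph{light} otherwise.

\begin{claim}\label{claim:light}
For every plane $\pi$, the probability that some light candidate fits at both $\xi_1$ and $\xi_2$ is at most $3/\ell$.
\end{claim}
\begin{proof}
At a point where the distinct candidates take pairwise distinct values, at most $2\ell$ of them fit. The other points make up at most an $\ell^{24}E/q$ fraction of $\pi$, and at most $\ell^{12}$ candidates fit at each. Hence $\sum_P\mathrm{agr}(P)\le2\ell+\ell^{36}E/q\le3\ell$. The points $\xi_1,\xi_2$ are independent and uniform in $\pi$, so the probability in question is at most
\[
\sum_{P\text{ light}}\mathrm{agr}(P)^2\le\ell^{-2}\cdot3\ell.\qedhere
\]
\end{proof}

Call a plane $\pi$ \emph{bad} if some heavy candidate on $\pi$ is not of the form $(F\circ\Phi)|_\pi$ with $F\in\mc H$.

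\begin{claim}\label{claim:heavy}
At most a $1/\ell$ fraction of the planes are bad.
\end{claim}
\begin{proof}
Suppose not. On each bad plane, let $P_\pi$ be a heavy candidate that makes it bad. On the other planes let $P_\pi=0$. If each $\varphi(\xi)$ is chosen uniformly from $M(\Phi(\xi))$, then for a random plane $\pi$ and a random $\xi\in\pi$,
\[
\Pr[\pi\text{ is bad and }P_\pi(\xi)=\varphi(\xi)]\ge\frac1\ell\cdot\frac1{\ell^2}\cdot\frac1{2\ell}.
\]
Fix a choice of $\varphi$ for which this inequality holds. Apply Theorem~\ref{thm:ldt} with degree $E'$ and $\eta=\ell^{-4}/4$, which our choice of $q$ permits. With probability at least $\eta$, the plane is bad, $P_\pi(\xi)=\varphi(\xi)$, and $P_\pi$ is the restriction of a member of $\mc Q$. So some $Q\in\mc Q$ satisfies
\[
\Pr[\pi\text{ is bad, }P_\pi=Q|_\pi\text{ and }Q(\xi)=\varphi(\xi)]\ge\eta^2/c_0\ge2\delta .
\]
In particular, $P_\pi=Q|_\pi$ for some bad plane $\pi$. Also, $\xi$ is uniform in $\F^5$, so $Q(\xi)\in M(\Phi(\xi))$ for at least a $2\delta$ fraction of $\xi\in\F^5$.

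It follows that at least $\delta q-2$ values $t\notin\{0,1\}$ satisfy $\Pr_z[Q(t,z)\in M(\Phi(t,z))]\ge\delta$. For each such $t$, the map $z\mapsto\Phi(t,z)$ is an affine bijection. Hence there is $F_t\in\mc H$ with $Q(t,z)=F_t(\Phi(t,z))$ for all $z$. A single $F\in\mc H$ serves at least $(\delta q-2)/\Lambda>2E'$ values of $t$. For fixed $z$, the difference $Q(t,z)-F(\Phi(t,z))$ has degree at most $2E'$ in $t$, so it vanishes for all $t$.

Therefore $Q=F\circ\Phi$ on $\F^5$. On the bad plane found above we get $P_\pi=(F\circ\Phi)|_\pi$, which contradicts the choice of $P_\pi$.
\end{proof}

Consider the following four events.
\begin{enumerate}[itemsep=0em,topsep=0.3em]
\item The conclusion of the lemma fails for the call $\Eval(N',\sigma_1,\sigma_2)$.
\item Some light candidate on $\pi$ fits at both $\xi_1$ and $\xi_2$.
\item The plane $\pi$ is bad.
\item The coordinate $t$ is constant on $\pi$.
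\end{enumerate}
By induction, the first has probability at most $5(h-1)/\ell$ for each choice of $\pi,\sigma_1,\sigma_2$. The others have probabilities at most $3/\ell$, $1/\ell$ and $1/q$. The sum is at most $5h/\ell$.

Suppose none of them occurs, and take any listed view, with output $(e_1,e_2)$. Its recursive call outputs $(g(\sigma_1),g(\sigma_2))$ for some $g\in\mc F_{N'}$. Let $P$ be the candidate~\eqref{eq:candidate} formed from $(e_1,e_2)$ and $g$. The view gives $\point_j[N,\Phi(\xi_j)]$ the value $P(\xi_j)$, so $P$ fits at both points. Thus $P$ is heavy, and $P=(F\circ\Phi)|_\pi$ for some $F\in\mc H$. The plane contains a point with $t=0$ and a point with $t=1$. Evaluating there gives $e_1=F(\iota(u_1))$ and $e_2=F(\iota(u_2))$, as required.
\end{proof}

\subsection{From the Verifier to the Challenge System}

It remains to connect the verifier to the hidden word. We hash field elements to the smaller alphabet $[A]$. This lets the number of steps exceed the alphabet size, which is what paid for the length of a row in Claim~\ref{claim:offline}.

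\begin{proof}[Proof of Theorem~\ref{thm:system}]
Identify $[A]$ with $\F_2^{\log A}$, and fix a surjective $\F_2$-linear map $\hash\colon\F\to[A]$. For distinct $e,e'\in\F$ and uniform $\lambda\in\F$, we have $\hash(\lambda e)=\hash(\lambda e')$ with probability $1/A$. Fix points $\zeta_1,\dots,\zeta_m\in\F^2$ with distinct first coordinates.

A test $\omega$ consists of $u\in\F^2$, $\lambda\in\F$, and the random choices $(\pi,\sigma_1,\sigma_2)$ for all $L$ levels of $\Eval$. The challenges are the elements $b\in\F$. In step $i$, the test reads the variables of the run $\Eval(\mathrm{root},u,\zeta_i)$ with these random choices, and its views are the views of that run. A view with output $(e_1,e_2)$ is valid for $(\omega,a)$ if
\[
\hash(\lambda e_1)=a\qquad\text{and}\qquad e_2=b.
\]
The width is $3L+1$. There are at most $q^{15}$ planes, so $n\le q^{3+19L}$. All tests have the same number $s\le q^{2L+D_0^2}$ of views. Hence $nAs\le\ell^{O(L)}$, and $m=A\ell$ by definition.

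\paragraph{Completeness.} Given $b_1,\dots,b_m$, interpolation in the first variable gives a polynomial $f$ of degree less than $m\le D_L$ with $f(\zeta_i)=b_i$ for all $i$. Let $x_\omega=\hash(\lambda f(u))$. Under the assignment of Lemma~\ref{lem:complete}, each test in step $i$ has a listed view with output $(f(u),b_i)$. This view is valid for $(\omega,x_\omega)$.

\paragraph{Soundness.} Fix a word $y$ and a step $i$. For a bivariate polynomial $f$ of degree at most $E$, let $Y_f$ be the event that $\hash(\lambda f(u))=y_\omega$ for a uniformly random test $\omega$. Let $\theta=1/(4\Lambda)$, and let $\mc K$ be the set of such polynomials with $\Pr[Y_f]\ge\theta$. For $f\ne f'$,
\[
\Pr[Y_f\cap Y_{f'}]\le E/q+1/A\le\theta^2/2 .
\]
Lemma~\ref{lem:johnson} gives $|\mc K|\le8\Lambda\le q/2$. The set $\mc K$ depends only on $y$. So at least half of the challenges $b$ differ from $f(\zeta_i)$ for every $f\in\mc K$. We show that each such $b$ refutes $y$.

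Fix an $\ell$-list assignment, which may depend on $b$, and apply Lemma~\ref{lem:sound} at the root. Its conclusion fails for at most a $5L/\ell\le1/4$ fraction of the tests. If $y$ passes any other test, then that test lies in $Y_f$ for some $f\in\mc F_{\mathrm{root}}$ with $f(\zeta_i)=b$. No such $f$ belongs to $\mc K$, so these tests make up at most a $\Lambda\theta=1/4$ fraction. Altogether, $y$ passes at most half of the tests.
\end{proof}

\section{Algorithms with Additional Centers}\label{sec:augment}

We now prove Theorem~\ref{thm:augment}. We use the Poisson reduction of~\cite{CHM26} with one change: the rates are computed from \emph{expected} distances, which makes the generated requests oblivious. This controls only the norm of the expected distance vector. To control the expected norm, we run several independent copies of the $k$-server algorithm. Their analysis uses the filtering idea of Lin and Vitter~\cite{LV92}.

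\begin{lemma}\label{lem:copies}
Let $S$ be a random configuration of $k$ points, let $R\subseteq X$ be finite, and suppose $g(r)=\E[d(r,S)]$ is finite for all $r\in R$. Let $U$ be the union of $N\ge2$ independent copies of $S$. Then every monotone norm satisfies
\[
\E\bigl\|(d(r,U))_{r\in R}\bigr\|\le\bigl(4+2(2k)^{1/N}\bigr)\bigl\|(g(r))_{r\in R}\bigr\|.
\]
\end{lemma}
\begin{proof}
By Markov's inequality, the closed ball of radius $2g(r)$ around $r$ meets $S$ with probability at least $1/2$. Scan $R$ in order of increasing $g$, and keep a point if its ball is disjoint from the balls of the points already kept. The set $J$ of kept points has size at most $2k$. For each $r\in R$ there is $j\in J$ with $g(j)\le g(r)$ and $d(r,j)\le4g(r)$.

Let $Z=\max_{j\in J}d(j,U)/g(j)$, where $0/0=0$. Almost surely, $d(r,U)\le(4+Z)g(r)$ for all $r\in R$. Markov's inequality and independence give $\Pr[Z>\lambda]\le2k\lambda^{-N}$. Integrating this tail from $\lambda=(2k)^{1/N}$ gives $\E[Z]\le2(2k)^{1/N}$. The lemma follows by monotonicity.
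\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:augment}]
Let $\mc A$ be the $k$-server algorithm. For a request sequence $\sigma$, let $g_\sigma(r)$ be the expected distance from $r$ to the configuration of $\mc A$ after $\sigma$.

We generate a random sequence $\sigma(u)$ in continuous time. For $u\in(t-1,t]$, let $g(u)=(g_{\sigma(u)}(r))_{r\in R_t}$. Choose $z(u)\ge0$ with $\langle z(u),g(u)\rangle=\|g(u)\|$ and $\langle z(u),v\rangle\le\|v\|$ for all $v\ge0$. Such a vector exists by monotonicity~\cite[Lemma 2.1]{CHM26}. Append each $r\in R_t$ to the sequence at Poisson rate $z_r(u)$. Within a round the rates are bounded, and we update them only at arrivals.

Feed this sequence to $N$ independent copies of $\mc A$, all started at $C_0$. In round $t$, output the union of their configurations at a time $u_t\in(t-1,t]$ that minimizes $\|g(u)\|$. Neither the sequence nor the times $u_t$ depend on the random choices of the copies.

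Let $M$ be the expected total movement of one copy. Serving $r$ after $\sigma$ costs it at least $g_\sigma(r)$ in expectation, so
\[
M\ge\sum_t\E\int_{t-1}^t\langle z(u),g(u)\rangle\,\mathrm du\ge\sum_t\E\|g(u_t)\|.
\]
Apply Lemma~\ref{lem:copies} conditionally on the generated process. Our expected clustering cost is at most $(4+2(2k)^{1/N})M$. Our expected movement cost is at most $NM$, by the triangle inequality.

An offline $k$-server solution can follow the optimal CMC configurations $C_t^*$ and serve each generated request by a round trip. With $d_t^*=(d(r,C_t^*))_{r\in R_t}$, the round trips in round $t$ have expected cost $2\,\E\int_{t-1}^t\langle z(u),d_t^*\rangle\,\mathrm du\le2\|d_t^*\|$. The generated sequence is oblivious to $\mc A$, so $M\le2\alpha\cdot\cost^*+\beta$. This proves the theorem.
\end{proof}

\section{Conclusion and Discussion}\label{sec:conclusion}

Against adaptive online adversaries, online CMC is no harder than the $k$-server problem. Against oblivious adversaries the two problems separate as soon as we pass from $\ell_1$ to any other $\ell_p$-norm, and the separation already appears on the line.

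Our bounds are not tight. For $k$-center, the ratio lies between $k^{\Omega(1/\log\log k)}$ and $O(k)$. The $\log\log k$ in the exponent is the depth of our recursion. By Theorem~\ref{thm:reduction}, a challenge system with constant width and $nAs\le\ell^{O(1)}$ would give a polynomial lower bound. Constructing one resembles the sliding scale conjecture for PCPs~\cite{BGLR93}, although we know of no formal implication in either direction.

On the algorithmic side, it is open whether $k$ centers suffice for a ratio of $o(k)$ for all monotone norms, and whether $O(k)$ centers suffice for a polylogarithmic ratio. Our lower bound also leaves open the $\ell_1$-norm of radii.

\end{document}
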